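\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib,booktabs,tabularx}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cut}{\operatorname{cut}}
\allowdisplaybreaks

\begin{document}

\title{Counting Ground States of a Short-Range Spin Glass\\ by Boundary Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper counts the infinite-volume ground states of the nearest-neighbor spin glass on $\Z^d$ in which each spin takes $Q$ values and each bond carries an independent $Q\times Q$ table of Gaussian energies. For every $d\geq3$ and every sufficiently large fixed $Q$, the number of ground states that can be distinguished in a box of side $r$ is almost surely $\exp(\Theta(r^{d-1}))$. This is the largest order allowed by a nondegenerate short-range interaction. There is a continuum of pairwise incongruent ground states, every periodic metastate is atomless, and no translation-covariant measurable rule selects a ground state. The model has no symmetry, and none of its parameters grows with the volume. A three-dimensional short-range spin glass can therefore have infinitely many incongruent ground states. The proof requires $Q$ to be large and does not cover Ising spins.
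\end{abstract}

\section{Introduction}

Spin glasses, in which spins interact through random and conflicting couplings, are basic models of disordered matter and of random optimization. On an infinite lattice, a ground state is a configuration whose energy cannot be lowered by changing finitely many spins. Two ground states are incongruent if, after any symmetry has been factored out, they differ on a set of positive density. The number of such states measures how much of the bulk is left undetermined by the couplings.

Mean-field models are the standard point of reference. They have many unrelated states of low energy \citep{MPV}. Whether this survives in finite dimension has been disputed since the 1980s, when \citet{FH} argued that realistic spin glasses do not have many states. A simple upper bound is available. A ground state is determined inside a box by its values on the boundary, so at most $\exp(Cr^{d-1})$ of them can be distinguished in a box of side $r$. Can a short-range spin glass on $\Z^3$ have infinitely many incongruent ground states?\footnote{We set aside examples in which the multiplicity is produced by an exact symmetry, or by splitting the lattice into pieces that do not interact.} Can their number grow as fast as this bound permits? We show that both answers are positive.

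\subsection{An area law for ground states}

We study the nearest-neighbor model in which every pair of spin values on every bond has an independent Gaussian energy. It is the lattice version of the random energy model of \citet{Derrida}, considered in one dimension by \citet{FPR08} and in higher dimensions, by nonrigorous methods, by \citet{AB} and \citet{BCTT}. Let $\mathcal N(B_r)$ be the number of distinct restrictions of infinite-volume ground states to the box $B_r=[-r,r]^d\cap\Z^d$, and let $\partial B_r$ be its edge boundary. We prove that for $d\geq3$ and $Q\geq Q_0(d)$, almost surely,
\begin{equation}
Q^{c|\partial B_r|}\leq\mathcal N(B_r)\leq Q^{|\partial B_r|}\quad\text{for all large }r,\label{eq:intro}
\end{equation}
where $c>0$ depends only on $d$.

The proof compares the ground states of two finite systems that share their couplings in a large box and are independent elsewhere. If the couplings determined the ground state, the two configurations would agree on a large cluster around the origin. We show that the boundary of such a cluster has an energy cost proportional to its area. In dimension three or more, the fluctuations of the disorder are too small to pay this cost.

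\subsection{Why ground states are hard to count}

Proofs of multiplicity usually start from known candidate states and bound the cost of a wall between them. In a spin glass there are no known candidates, and no monotonicity is available to single out extremal states. Earlier work falls into three groups.

The first group constrains the possible answers for the model of \citet{EA}. Metastates, introduced by \citet{AW} and developed by \citet{NS97}, describe the limits of finite systems. \citet{ADNS} prove uniqueness of the metastate ground state pair on the half-plane. \citet{Chatterjee} proves disorder chaos and the existence of large excitations of low energy. \citet{Read14,Read22} studies the growth of the number of states visible in a window, and of its entropic version, the complexity, and proves upper bounds of the order of the surface area. These works do not establish that incongruent states exist.

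The second group obtains many states by leaving the fixed short-range setting. The highly disordered model of \citet{NS94} has couplings whose spread grows with the volume. \citet{Baumler} treats trees, and \citet{Pei} proves spin glass order on a hierarchical lattice. \citet{FPR26} prove replica symmetry breaking for power-law interactions in one dimension. \citet{MMP} and \citet{ALMP} show that the free energy and the local overlaps of the Edwards--Anderson model approach their mean-field values as $d\to\infty$. As the latter authors note, this remains consistent with a unique state in every fixed dimension. \citet{WF} propose short-range models with infinitely many states on heuristic grounds.

The third group concerns the stability of known states under weak disorder. The argument of \citet{IM} for the random-field Ising model was developed by \citet{Chalker} and \citet{FFS}, who controlled the disorder on all contours at once, and \citet{DZ} turned this into a Peierls proof of long-range order. There the two states and their surface tension are already present without disorder. In our model, both have to come from the disorder itself.

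\subsection{Contributions and positioning}

We obtain three results. First, we prove the area law \eqref{eq:intro}. More generally, in any connected window, the logarithm of the number of ground states and the entropy of the metastate are both comparable to the smallest cut around the window. Second, two independent samples from the metastate agree only on finite clusters, which yields a continuum of pairwise incongruent ground states. Third, no ground state is a translation-covariant function of the couplings, even with the help of additional independent randomness. To our knowledge, these are the first results of this kind for a nearest-neighbor spin glass on $\Z^d$ with a fixed, nondegenerate law of the couplings.

Several ingredients are borrowed. The log-concavity of Gaussian disorder conditioned on a sampled configuration is used by \citet{BM}, \citet{MMP}, \citet{ALMP}, and in works cited there. Our entropy estimate is of Han--Shearer type \citep{CGFS}. The coarse-graining of contours is that of \citet{FFS}, and its application to nonlinear functions of the disorder follows \citet{DZ}. The picture of a mismatch cost between amorphous states comes from the theory of structural glasses \citep{KTW,BB}. The new step is to derive this cost rigorously from the entropy of the boundary spins, without knowing the bulk energy.

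Section \ref{sec:model} defines the model and the counting problems. Section \ref{sec:method} presents the finite-volume estimates, and Section \ref{sec:theory} gives the main theorems. Section \ref{sec:conclusion} discusses their limits. Appendix \ref{app:tools} states the published results that we use, and Appendix \ref{app:proofs} contains all proofs.

\section{The spin glass, ground states and counting problems}\label{sec:model}

\subsection{The model}

Spins take values in $\Z_Q=\Z/Q\Z$, and we write $n=\log Q$. The graph is either $\Z^d$ or the torus $T_L=(\Z/L\Z)^d$, $L\geq3$, with nearest-neighbor edges. For a set of vertices $U$, let $E(U)$ be the set of edges with both ends in $U$, and $\partial U$ the set of edges with exactly one end in $U$. The ends of the edges in $\partial U$ form the inner boundary and the outer boundary of $U$.

Each edge $e=\{x,y\}$ carries a table $\omega_e:\Z_Q^{e}\to\mathbb R$. All entries of all tables are independent standard normal variables. For a finite set of edges $A$, put
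\begin{equation}
H_A(\sigma)=\sum_{e\in A}\omega_e(\sigma_e),\qquad M(A)=\max_\sigma H_A(\sigma),
\end{equation}
where a subscript on a configuration denotes restriction. The physical energy is $-H$, so ground states maximize $H$.

\begin{example}
Let $Q=2$ and label the spin values by $\pm1$. Then $\omega_e(s,t)=(g_0+g_1s+g_2t+g_3st)/2$ with independent standard normal $g_i$. This is the Edwards--Anderson model in a Gaussian field.
\end{example}

\begin{example}
Let $Q=2^p$, so that each site carries $p$ Ising spins. Expanding the tables in the Walsh basis gives an independent Gaussian coupling for each product of spins on the two ends of a bond. Our results cover every sufficiently large fixed $p$.
\end{example}

A typical realization of $\omega$ has no symmetry, but its law has a gauge invariance. For a configuration $\pi$, define
\[
\omega^\pi_e(\eta)=\omega_e(\eta+\pi_e).
\]
For fixed $\pi$, the disorder $\omega^\pi$ has the law of $\omega$. The value of $H$ at $\sigma$ under $\omega^\pi$ equals its value at $\sigma+\pi$ under $\omega$.

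\subsection{Ground states, periodic limits and metastates}

A configuration $\sigma\in\Z_Q^{\Z^d}$ is a \emph{ground state} if
\[
\sum_e\big(\omega_e(\sigma_e)-\omega_e(\tau_e)\big)\geq0
\]
whenever $\tau$ differs from $\sigma$ at finitely many sites. Two ground states are \emph{incongruent} if the sites where they differ have positive density along the boxes $B_r$. For a finite window $W$, let $\mathcal N(W)$ be the number of distinct restrictions of ground states to $W$,\footnote{The pairs $(\omega,\sigma)$ for which $\sigma$ is a ground state form a closed set, and the configuration space is compact. Hence $\mathcal N(W)$ is measurable.} and let
\[
\cut(W)=\min\{|\partial U|:W\subset U\subset\Z^d,\ U\text{ finite}\}.
\]
Every axis-parallel line that meets a finite set $U$ contains at least two edges of $\partial U$. Hence $\cut(B_r)=|\partial B_r|=2d(2r+1)^{d-1}$, and $\cut(W)>2d$ when $|W|\geq2$. Almost surely there are no ties, so a ground state is determined on $U$ by its values on the inner boundary. This gives
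\begin{equation}
\mathcal N(W)\leq Q^{\cut(W)}.\label{eq:upper}
\end{equation}

On $T_L$ the maximizer $\sigma$ of $H_{E(T_L)}$ is almost surely unique. Extend $(\omega,\sigma)$ periodically to $\Z^d$. The resulting laws are tight, and we call any subsequential weak limit $\bP$ as $L\to\infty$ a \emph{periodic limit}. It is translation invariant. Under $\bP$, the disorder has its original law and $\sigma$ is a ground state. The conditional law $\kappa_\omega$ of $\sigma$ given $\omega$ is the associated \emph{metastate}. Its complexity in $W$ is the conditional Shannon entropy $\Ent(\sigma_W\mid\omega)$, where the conditioning is on all the couplings of $\Z^d$.

\section{The approach: boundary entropy and agreement clusters}\label{sec:method}

Throughout, $c,C,c_0,C_1,\ldots$ denote positive constants that depend only on $d$. The unnumbered ones may change from line to line.

\begin{assumption}\label{ass:main}
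The dimension satisfies $d\geq3$, and $Q\geq Q_0(d)$ for a sufficiently large constant $Q_0(d)$.
\end{assumption}

We also set $\gamma=(d-2)/(d-1)$.

\subsection{Boundary entropy and the gain from a free boundary}

Let $a_L=\E M(E(T_L))/|E(T_L)|$ be the mean optimal value per edge on the torus. The standard bound on Gaussian maxima gives $0\leq a_L\leq\sqrt{2n/d}$. We never need its exact value.

\begin{proposition}\label{prop:basic}
Let $\sigma$ be the ground state on $T_L$.

(i) The configuration $\sigma$ is uniformly distributed and independent of $\omega^\sigma$.

(ii) For all real numbers $(u_e)$,
\[
\E\exp\Big(\sum_eu_e\big(\omega_e(\sigma_e)-a_L\big)\Big)\leq\exp\Big(\frac12\sum_eu_e^2\Big).
\]

(iii) For every $U\subset T_L$,
\[
\Ent(\sigma_U\mid\omega_{E(U)})\geq\frac{n}{2d}|\partial U|.
\]
\end{proposition}

Part (ii) says that the energy of the ground state is spread as evenly as a sum of independent Gaussian variables. Part (iii) says that the couplings inside $U$ leave exponentially many candidates for $\sigma_U$. Most candidates have nearly the same energy. When the boundary of $U$ is free, one can choose among them and improve on the bulk value.

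\begin{proposition}\label{prop:gain}
Under Assumption \ref{ass:main}, let $U\subset B_r$ be connected with $|U|\geq2$, and let $L\geq2r+4$. Then
\[
\E M(E(U))\geq a_L|E(U)|+c_1\sqrt n\,|\partial U|.
\]
\end{proposition}

It is essential that the bulk term contains the exact constant $a_L$. Any error proportional to the volume would exceed the surface term for large $U$.

\subsection{Agreement clusters of two coupled systems}

Let $R\geq1$ and $L,L'\geq4R+4$, and identify $B_{2R+1}$ with its images in $T_L$ and $T_{L'}$. Take disorders $\omega$ on $T_L$ and $\omega'$ on $T_{L'}$ that coincide on $E(B_R)$ and are otherwise independent. Let $\sigma$ and $\sigma'$ be their ground states. The \emph{agreement cluster} $\mathcal A$ is the connected component of the origin in $\{x\in B_{2R+1}:\sigma_x=\sigma'_x\}$. It is empty if $\sigma_0\neq\sigma'_0$.

\begin{proposition}\label{prop:cluster}
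Under Assumption \ref{ass:main}, for every integer $m>2d$ there is an event $\mathcal G_m$, determined by $\omega'$, such that
\[
\PP(\mathcal G_m^c)\leq Q^{-c_2m^\gamma},\qquad
\PP\big(\mathcal G_m\cap\{\cut(\mathcal A)\geq m\}\big)\leq Q^{-c_2m}+\varepsilon_R,
\]
where $\varepsilon_R=(2R+3)^d2^{-R}$.
\end{proposition}

These bounds do not deteriorate as the shared box grows. Resampling couplings arbitrarily far away thus changes the ground state near the origin with high probability. The exponents $m^\gamma$ and $m$ have different roles below. The first controls the exceptional disorder, and the second produces the area law.

\section{Infinite-volume theory of ground states}\label{sec:theory}

We now fix an arbitrary periodic limit $\bP$ with metastate $\kappa_\omega$.

\subsection{The number of ground states in a window}

The main result says that the ground state cannot be guessed in a window, even by an observer who knows every coupling and is allowed exponentially many guesses.

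\begin{theorem}\label{thm:list}
Under Assumption \ref{ass:main}, let $W$ be finite and connected with $|W|\geq2$, and put $m=\cut(W)$. Let $\mathcal L(\omega)\subset\Z_Q^W$ depend measurably on $\omega$, with $|\mathcal L(\omega)|\leq Q^{c_0m}$. Then
\[
\bP\big(\sigma_W\in\mathcal L(\omega)\big)\leq Q^{-c_0m^\gamma}.
\]
\end{theorem}

Suitable choices of the list give lower bounds that match \eqref{eq:upper} up to the constant in the exponent.

\begin{corollary}\label{cor:area}
Under the conditions of Theorem \ref{thm:list},
\[
\PP\big(Q^{c_0m}<\mathcal N(W)\leq Q^m\big)\geq1-Q^{-c_0m^\gamma},\qquad
\frac{c_0}{2}\,m\log Q\leq\Ent(\sigma_W\mid\omega)\leq m\log Q.
\]
In particular, \eqref{eq:intro} holds almost surely with $c=c_0$.
\end{corollary}

The entropy bound shows that the many ground states do not arise only from boundary conditions tailored to the couplings. They are the ones that appear in large periodic systems.

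\subsection{Incongruence}

Let $\bP^{(2)}$ be the law of $(\omega,\sigma,\sigma')$, where $\sigma$ and $\sigma'$ are drawn independently from $\kappa_\omega$.

\begin{theorem}\label{thm:incongruent}
Under Assumption \ref{ass:main}, the following assertions hold.

(i) For every edge $e$, we have $\bP^{(2)}(\sigma_e=\sigma'_e)\leq Q^{-c_0}$.

(ii) Almost surely under $\bP^{(2)}$, all connected components of $\{x:\sigma_x=\sigma'_x\}$ are finite, and $\sigma$ and $\sigma'$ are incongruent.

(iii) For almost every $\omega$, the metastate $\kappa_\omega$ is atomless, and there is a family of pairwise incongruent ground states with the cardinality of the continuum.
\end{theorem}

One consequence is chaotic size dependence. If the tori are all built from a single realization of $\omega$, their ground states do not converge in probability along any deterministic subsequence. Otherwise the corresponding metastate would be a point mass.

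\subsection{Absence of a covariant selection}

Theorem \ref{thm:incongruent} leaves open whether some distinguished ground state can be computed from the couplings. In the random-field Ising model, for instance, the maximal ground state can. Here this is impossible.

\begin{theorem}\label{thm:factor}
Under Assumption \ref{ass:main}, let $\zeta=(\zeta_x)_{x\in\Z^d}$ be i.i.d.\ real random variables independent of $\omega$. There is no measurable map $(\omega,\zeta)\mapsto\tau(\omega,\zeta)$ that commutes with translations and whose value is almost surely a ground state for $\omega$.
\end{theorem}

\section{Conclusion and discussions}\label{sec:conclusion}

A nearest-neighbor spin glass with finitely many spin values and independent Gaussian energies can have, in dimension three, as many ground states as locality allows. The surface tension that separates these states comes from the entropy of boundary patterns. The condition $d\geq3$ is needed to control the disorder on all contours at once, in Lemma \ref{lem:chain}. Table \ref{tab:compare} places the result among the closest rigorous ones.

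\begin{table}[ht]
\centering\small
\caption{Rigorous results related to the multiplicity of spin glass states}\label{tab:compare}
\begin{tabularx}{\textwidth}{@{}lXX@{}}
\toprule
Work & Setting & Conclusion\\
\midrule
\citet{Read22} & Short range, fixed $d$ & Upper bounds on complexity\\
\citet{FPR26} & Power-law couplings, $d=1$ & Nontrivial overlap at low temperature\\
\citet{ALMP} & Nearest neighbor, $d\to\infty$ & Parisi law on a $d$-dependent scale\\
This paper & Nearest neighbor, fixed $d\geq3$, fixed large $Q$ & Incongruent ground states, with matching growth order\\
\bottomrule
\end{tabularx}
\end{table}

The argument has clear limits. The tension $c_1\sqrt{\log Q}$ must dominate constants that come from counting contours. We therefore prove nothing for the Ising Edwards--Anderson model, whose number of ground states in $d\geq3$ remains open. We have not computed $Q_0(d)$ or the exact constant in the area law, and all our results concern zero temperature.

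\appendix

\section{Standard tools}\label{app:tools}

A random variable $Z$ is \emph{$v$-subgaussian} if $\E e^{uZ}\leq e^{vu^2/2}$ for all real $u$. It then satisfies $\E Z=0$, $\operatorname{Var}Z\leq v$ and $\PP(Z>s)\leq e^{-s^2/(2v)}$ for $s\geq0$. By H\"older's inequality, a sum of three $v$-subgaussian variables is $9v$-subgaussian. By the variational formula for relative entropy, any other law $\PP'$ satisfies
\begin{equation}
|\E'Z|\leq\sqrt{2v\,\mathrm{KL}(\PP'\,\|\,\PP)}.\label{eq:DV}
\end{equation}
We use the following published results.

\begin{enumerate}
\item[(T1)] \emph{Concentration} \citep[Chapter 5]{Ledoux}. Let $\xi\in\mathbb R^N$ have density $\exp(-|x|^2/2-\phi(x))$ with $\phi$ smooth and convex. If $f$ is $K$-Lipschitz, then $f(\xi)-\E f(\xi)$ is $K^2$-subgaussian.

\item[(T2)] \emph{Log-concavity} \citep{Prekopa}. If $\mathsf g$ is the standard Gaussian measure and $K$ is convex, then $u\mapsto\mathsf g(K-u)$ is log-concave.

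\item[(T3)] \emph{Sudakov's bound} \citep[Theorem 3.18]{LT}. If $(G_1,\ldots,G_N)$ is a centered Gaussian vector with $\E(G_i-G_j)^2\geq s^2$ for $i\neq j$, then $\E\max_iG_i\geq cs\sqrt{\log N}$.

\item[(T4)] \emph{Harris's inequality} \citep{Harris}. Under a product measure on $\mathbb R^N$, an increasing event and a decreasing event are nonpositively correlated.

\item[(T5)] \emph{Lattice geometry.} If $U\subset\Z^d$ is finite and both $U$ and its complement are connected, then the outer boundary of $U$ is connected for $\ell^\infty$-adjacency \citep{Timar}. Every finite $U$ satisfies the isoperimetric bound $|U|\leq|\partial U|^{d/(d-1)}$. For a box $D$ with side lengths in $\{\ell,2\ell\}$, the discrete $\ell^1$ Poincar\'e inequality gives
\begin{equation}
\min(|D\cap U|,|D\setminus U|)\leq C\ell\,|\partial U\cap E(D)|.\label{eq:poincare}
\end{equation}

\item[(T6)] \emph{Mycielski's theorem} \citep{Mycielski}. Let $\kappa$ be an atomless Borel probability measure on a Polish space, and let $\mathcal R$ have full $\kappa\otimes\kappa$ measure. There is a set with the cardinality of the continuum all of whose pairs of distinct elements lie in $\mathcal R$.
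\end{enumerate}

\section{Lemmas and proofs}\label{app:proofs}

\subsection{Proof of Proposition \ref{prop:basic}}

\begin{proof}
Let $K$ be the convex cone of disorders for which the zero configuration is a maximizer. Up to a null set, $\{\sigma=\pi\}=\{\omega^\pi\in K\}$. By gauge invariance, this event has probability $\mathsf g(K)$ for every $\pi$. Conditionally on it, $\omega^\sigma$ has law $\mathsf g(\cdot\mid K)$. This proves (i).

Completing the square gives
\[
\log\E e^{\langle u,\omega^\sigma\rangle}-\frac{|u|^2}{2}=\log\frac{\mathsf g(K-u)}{\mathsf g(K)}.
\]
By (T2) this function of $u$ is concave. It is therefore bounded by its tangent at zero, which is $\langle u,\E\omega^\sigma\rangle$. We have $\omega^\sigma_e(0,0)=\omega_e(\sigma_e)$, and its mean is $a_L$ because the torus is edge-transitive. Taking $u$ supported on these entries proves (ii).

For (iii), write $I$ for mutual information. The tables are independent, so for $e\notin A$ the quantity
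\[
I(\sigma;\omega_e\mid\omega_A)=I\big((\sigma,\omega_A);\omega_e\big)
\]
is nondecreasing in $A$. For an ordering of the edges, let $P_e$ be the set of predecessors of $e$. The chain rule gives
\[
I(\sigma;\omega_{E(U)})=\sum_{e\in E(U)}I(\sigma;\omega_e\mid\omega_{P_e\cap E(U)})\leq\sum_{e\in E(U)}I(\sigma;\omega_e\mid\omega_{P_e}).
\]
Average over all orderings. By edge-transitivity, the average of $I(\sigma;\omega_e\mid\omega_{P_e})$ does not depend on $e$. The sum of these terms over all $dL^d$ edges is $I(\sigma;\omega)=nL^d$, so each average equals $n/d$. Since $2d|U|=2|E(U)|+|\partial U|$,
\[
\Ent(\sigma_U\mid\omega_{E(U)})=n|U|-I(\sigma_U;\omega_{E(U)})\geq n|U|-\frac nd|E(U)|=\frac n{2d}|\partial U|.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:gain}}

\begin{proof}
Regard $U$ as a subset of $T_L$, with ground state $\sigma$. Put $k=|\partial U|$. Let $S$ be the inner boundary of $U$, and let $D$ be the set of edges of $E(U)$ that touch $S$. Then $|S|\leq k$ and $|D|\leq2dk$. Every vertex of $S$ belongs to an edge of $D$, because $U$ is connected and $|U|\geq2$. By (T5), $|E(U)|\leq dk^2$.

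Fix $t\in(0,1)$, to be chosen later. Let $b_e=\sqrt{1-t^2}$ on $D$ and $b_e=1$ on $E(U)\setminus D$. With an independent copy $g$ of the disorder, the tables
\[
\tilde\omega_e=b_e\omega_e+t\mathbf 1_{\{e\in D\}}g_e,\qquad e\in E(U),
\]
are again standard. It suffices to bound the mean of the corresponding maximum $\tilde M$.

\emph{Step 1. Many boundary patterns have a good extension.} Put
\[
z=a_L\sum_{e\in E(U)}b_e-k\sqrt{2d\log(4d)}.
\]
Let $\mathcal T$ be the set of $\eta\in\Z_Q^S$ that have an extension $\tau\in\Z_Q^U$ with $\sum_{e\in E(U)}b_e\omega_e(\tau_e)\geq z$. This set is determined by $\omega_{E(U)}$. By Proposition \ref{prop:basic}(ii), $\PP(\sigma_S\notin\mathcal T)\leq1/(4d)$.

The configuration $\sigma_U$ is determined by $\sigma_S$ and $\omega_{E(U)}$. We apply Proposition \ref{prop:basic}(iii) and split according to whether $\sigma_S\in\mathcal T$:
\[
\frac{nk}{2d}\leq\Ent(\sigma_S\mid\omega_{E(U)})\leq\log2+\E\log\max(|\mathcal T|,1)+\frac{nk}{4d}.
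\]
For large $n$, the expectation on the right is thus at least $nk/(5d)$. Since $|\mathcal T|\leq e^{nk}$, we obtain
\begin{equation}
\PP\big(|\mathcal T|\geq e^{\delta nk}\big)\geq\delta,\qquad\delta=\frac1{10d}.\label{eq:many}
\end{equation}

\emph{Step 2. Choosing among the patterns gains energy.} Fix $\omega$ in the event in \eqref{eq:many}. A Hamming ball of radius $\delta k/2$ in $\Z_Q^S$ has at most $2^ke^{\delta nk/2}$ elements. For large $n$, a greedy selection therefore gives at least $e^{\delta nk/4}$ patterns in $\mathcal T$ whose pairwise distances exceed $\delta k/2$. Choose for each of them an extension $\tau$ as in Step 1.

Any two of these extensions differ on at least $\delta k/4$ edges of $D$. The Gaussian variables $\sum_{e\in D}g_e(\tau_e)$ thus have pairwise mean squared distances at least $\delta k/2$. By (T3), their expected maximum is at least $c_3\sqrt n\,k$, where we may take $c_3\leq1$. Using $a_L\leq\sqrt n$ and $1-\sqrt{1-t^2}\leq t^2$, we get
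\[
\E[\tilde M\mid\omega]\geq z+tc_3\sqrt n\,k\geq a_L|E(U)|+(c_3t-2dt^2)\sqrt n\,k-Ck.
\]

\emph{Step 3. Passing to the mean.} The last inequality holds with probability at least $\delta$. By (T1), $\operatorname{Var}\E[\tilde M\mid\omega]\leq\operatorname{Var}\tilde M\leq|E(U)|\leq dk^2$. Chebyshev's inequality shows that $\E\tilde M$ satisfies the same lower bound, with $C$ increased by $\sqrt{d/\delta}$. Choose $t=c_3/(4d)$. The claim follows for large $n$ with $c_1=c_3^2/(16d)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cluster}}

Let $\mathcal C_k$ be the family of finite sets $U\subset\Z^d$ such that $0\in U$, $|\partial U|=k$, and both $U$ and its complement are connected. We first need a uniform bound over this family. The argument is that of \citet{FFS}, and we include it in the form required here.

\begin{lemma}\label{lem:chain}
Let $d\geq3$. Then $|\mathcal C_k|\leq e^{Ck}$. Let $(X_U)$ be random variables indexed by the finite subsets of $\Z^d$, such that $X_\emptyset=0$ and $X_U-X_V$ is $18d|U\triangle V|$-subgaussian. Then, for all $k\geq1$ and $\lambda\geq C$,
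\[
\PP\big(X_U>\lambda k\text{ for some }U\in\mathcal C_k\big)\leq\exp(-c\lambda^2k^\gamma).
\]
\end{lemma}

\begin{proof}
For $\ell=2^j$, tile $\Z^d$ by the cubes $\ell z+[0,\ell)^d$, $z\in\Z^d$. For $U\in\mathcal C_k$, let $U_j$ be the union of the cubes that are at least half filled by $U$. Thus $U_0=U$. Applying \eqref{eq:poincare} to each cube gives $|U\triangle U_j|\leq C2^jk$.

Call a pair of adjacent cubes a \emph{face} of $U_j$ if exactly one of them lies in $U_j$. By \eqref{eq:poincare}, the union of such a pair contains at least $c\ell^{d-1}$ edges of $\partial U$. Each edge lies in at most $2d$ such unions. Hence $U_j$ has at most $f_j=\lfloor C_1k\ell^{1-d}\rfloor$ faces, for some $C_1\geq1$. Let $J$ be the first index with $f_J=0$. Then $U_J=\emptyset$ and $2^J\leq Ck^{1/(d-1)}$.

We next bound the number $N_j$ of possible sets $U_j$ for $j<J$. A finite union of cubes is determined by its faces, and each face contains a vertex of the outer boundary of $U$. This boundary has at most $k$ vertices and is $\ell^\infty$-connected by (T5). It also comes within distance $k$ of the origin: if a segment of a coordinate axis lies in $U$, each of its vertices lies on a different transverse line containing an edge of $\partial U$. So a walk from the origin with at most $3k$ steps of $\ell^\infty$-length one visits the whole outer boundary.

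If $U_j\neq\emptyset$, list its faces in the order in which this walk meets them, repeating the last one until the list has length $f_j$. Record each face by its direction and the index $z$ of its lower cube. The successive differences of the indices, starting from zero, form a vector in $\Z^{df_j}$ of $\ell^1$-norm at most
\[
C(k/\ell+f_j)\leq Cf_j\ell^{d-2}.
\]
There are at most $(2e(1+s/p))^p$ vectors in $\Z^p$ of $\ell^1$-norm at most $s$. Consequently,
\[
\log N_j\leq Cf_j(j+1)\leq Ck(j+1)2^{-j(d-1)}.
\]
The case $j=0$ bounds $|\mathcal C_k|$. Also $N_J=1$.

Write $X_U=\sum_{j<J}(X_{U_j}-X_{U_{j+1}})$. The $j$th increment is $v_j$-subgaussian with $v_j=C2^jk$, and it is one of at most $N_jN_{j+1}$ random variables. For $u>0$, set
\[
t_j^2=2v_j\big(\log(N_jN_{j+1})+u+J-j\big).
\]
Outside an event of probability at most $\sum_{j<J}e^{-u-(J-j)}\leq e^{-u}$, every increment of level $j$ is at most $t_j$, for every $j<J$. Since $d\geq3$ and $2^Jk\leq Ck^{2-\gamma}$,
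\[
\sum_{j<J}t_j\leq Ck\sum_{j\geq0}\sqrt{j+2}\;2^{-j(d-2)/2}+C\sqrt{2^Jk(u+1)}\leq Ck\big(1+\sqrt{u/k^\gamma}\big).
\]
Taking $u=c\lambda^2k^\gamma$ with $c$ small completes the proof.
\end{proof}

We can now prove Proposition \ref{prop:cluster}.

\begin{proof}
Primes refer to the system on $T_{L'}$, and $F'=M'(E(T_{L'}))$ is its optimal value.

\emph{Step 1. The good event.} For $U\subset T_{L'}$, with complement $U^c$ in $T_{L'}$, define
\begin{equation}
X_U=H'_{E(U)}(\sigma')-a_{L'}|E(U)|+\E[F'\mid\omega'_{E(U^c)}]-F'.\label{eq:X}
\end{equation}
For finite $U\subset\Z^d$, define $X_U$ through the projection of $U$ to the torus. Projection does not increase the size of symmetric differences, and $X_\emptyset=0$.

Replacing $U$ by $V$ changes each of $E(U)$ and $E(U^c)$ by at most $v=2d|U\triangle V|$ edges. By Proposition \ref{prop:basic}(ii), the change in the first two terms of \eqref{eq:X} is $v$-subgaussian. For edge sets $A_1\subset A_2$, the function $\E[F'\mid\omega'_{A_2}]$ is $|A_2\setminus A_1|^{1/2}$-Lipschitz in $\omega'_{A_2\setminus A_1}$, because each configuration uses one entry of each table. By (T1), applied conditionally on $\omega'_{A_1}$, the difference
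\[
\E[F'\mid\omega'_{A_2}]-\E[F'\mid\omega'_{A_1}]
\]
is $|A_2\setminus A_1|$-subgaussian. We use this twice, with $A_1=E(U^c)\cap E(V^c)$. It follows that $X_U-X_V$ is $9v$-subgaussian, as Lemma \ref{lem:chain} requires.

Let $\mathcal G_m$ be the event that $X_U\leq c_1\sqrt n\,k/3$ for all $k\geq m$ and all $U\in\mathcal C_k$. For large $n$, the lemma gives
\[
\PP(\mathcal G_m^c)\leq\sum_{k\geq m}e^{-cnk^\gamma}\leq e^{-cnm^\gamma/2}.
\]

\emph{Step 2. The agreement cluster has an outer contour.} Let $\pi$ vanish on $B_R$ and have independent uniform values elsewhere on $T_{L'}$, independently of the disorders. Replacing $\omega'$ by $(\omega')^\pi$ leaves the shared tables unchanged and preserves the joint law of $(\omega,\omega')$. It replaces $\sigma'$ by $\sigma'-\pi$. Hence the events $\{\sigma_x=\sigma'_x\}$, $x\in B_{2R+1}\setminus B_R$, are independent and have probability $1/Q$.

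If $\mathcal A\not\subset B_{2R}$, there is a self-avoiding path of $R+1$ such agreeing vertices that starts in $B_{R+1}$. For $Q\geq4d$, this has probability at most $(2R+3)^d(2d)^RQ^{-R-1}\leq\varepsilon_R$.

Suppose instead that $\mathcal A\subset B_{2R}$ and $\cut(\mathcal A)\geq m$. Let $U$ be the complement of the infinite component of $\Z^d\setminus\mathcal A$. Then $U\subset B_{2R}$ and $U\in\mathcal C_k$ for some $k\geq m$. Moreover, the following event occurs:
\[
\mathcal I_U=\{\sigma'_x=\sigma_x\text{ and }\sigma'_y\neq\sigma_y\text{ for all }\{x,y\}\in\partial U\text{ with }x\in U\}.
\]

\emph{Step 3. A fixed contour is unlikely.} Fix a deterministic $U\in\mathcal C_k$ with $U\subset B_{2R}$ and $k\geq m$. Since $k>2d$, we have $|U|\geq2$. Let $A=E(U^c)$. For $\eta\in\Z_Q^U$, put
\[
Y_\eta=\max\{H'_{A\cup\partial U}(\tau):\tau_U=\eta\},\qquad\bar Y=\E[Y_\eta\mid\omega'_A].
\]
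By gauge invariance at the vertices of $U$, the variable $\bar Y$ does not depend on $\eta$. Take for $\eta$ the maximizer of $H'_{E(U)}$, which is independent of $\omega'_{A\cup\partial U}$. Then $F'\geq M'(E(U))+Y_\eta$, and Proposition \ref{prop:gain} yields
\begin{equation}
\E[F'\mid\omega'_A]\geq a_{L'}|E(U)|+c_1\sqrt n\,k+\bar Y.\label{eq:lower}
\end{equation}

For a configuration $\rho$ on $T_L$, let $Y^\perp_\rho$ be the maximum that defines $Y_{\rho_U}$, restricted to those $\tau$ with $\tau_y\neq\rho_y$ at every vertex $y$ of the outer boundary of $U$. On $\mathcal I_U$, the configurations $\sigma$ and $\sigma'$ agree on the inner boundary, so
\[
F'\leq H'_{E(U)}(\sigma')+Y^\perp_\sigma.
\]
Combining this with \eqref{eq:X} and \eqref{eq:lower} gives $Y^\perp_\sigma-\bar Y\geq c_1\sqrt n\,k-X_U$ on $\mathcal I_U$. Therefore
\begin{equation}
\mathcal I_U\cap\mathcal G_m\subset\{Y^\perp_\sigma>\bar Y+s\},\qquad s=c_1\sqrt n\,k/2.\label{eq:inclusion}
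\end{equation}

To bound the probability on the right, fix $\rho$. Let $\xi$ be the vector of entries $\omega'_e(\eta)$ with $e\in\partial U$ and $\eta\neq\rho_e$. On shared edges these are also entries of $\omega$. Let $\mathcal F$ be generated by all the other independent Gaussian variables in the two systems.

The variable $Y^\perp_\rho$ is a function of $\xi$ and $\omega'_A$ alone. It is increasing and $\sqrt k$-Lipschitz in $\xi$, and
\[
\E[Y^\perp_\rho\mid\mathcal F]=\E[Y^\perp_\rho\mid\omega'_A]\leq\bar Y.
\]
The event that $\rho$ is a maximizer for $\omega$ is decreasing in $\xi$, because $\rho$ uses none of these entries. By (T4) and (T1),
\[
\PP\big(\sigma=\rho,\ Y^\perp_\rho>\bar Y+s\mid\mathcal F\big)\leq\PP(\sigma=\rho\mid\mathcal F)\,e^{-s^2/(2k)}.
\]
Take expectations and sum over $\rho$. With \eqref{eq:inclusion}, this gives
\[
\PP(\mathcal I_U\cap\mathcal G_m)\leq e^{-c_1^2nk/8}.
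\]

\emph{Step 4. Summing over contours.} By Steps 2 and 3 and the bound on $|\mathcal C_k|$,
\[
\PP\big(\mathcal G_m\cap\{\cut(\mathcal A)\geq m\}\big)\leq\varepsilon_R+\sum_{k\geq m}e^{Ck-c_1^2nk/8}\leq\varepsilon_R+e^{-c_1^2nm/16}
\]
for large $n$. Together with Step 1, this proves the proposition.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:list} and Corollary \ref{cor:area}}

For $W\subset B_R$ and $\eta\in\Z_Q^W$, let $p_{L,R}(\eta)$ be the conditional probability of $\{\sigma_W=\eta\}$ given $\omega_{E(B_R)}$ on $T_L$. Let $p_R(\eta)$ be the same conditional probability under $\bP$. The law of $\omega_{E(B_R)}$ does not depend on $L$ for large $L$, and bounded continuous functions are dense in its $L^2$ space. Hence, along the subsequence that defines $\bP$,
\begin{equation}
p_{L,R}(\eta)\longrightarrow p_R(\eta)\quad\text{weakly in }L^2.\label{eq:weak}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:list}]
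By translation invariance, we may assume $0\in W$. The map $\mathcal L$ takes finitely many values. It can thus be approximated in probability by maps that take values in the same set and depend on finitely many tables. It suffices to treat such a map.

Choose $R$ so large that $W\subset B_R$ and $\mathcal L$ depends only on $\omega_{E(B_R)}$. Apply Proposition \ref{prop:cluster} with $L'=L$, and write $p=p_{L,R}$. Given $\omega'$, the law of $\sigma_W$ is $p$. Since $W$ is connected, $\sigma_W=\sigma'_W$ implies $W\subset\mathcal A$, and hence $\cut(\mathcal A)\geq m$. Thus
\[
\E\big[p(\sigma'_W)\mathbf 1_{\mathcal G_m}\big]\leq Q^{-c_2m}+\varepsilon_R.
\]
Put $\theta=Q^{-c_2m/2}$ and $c_0=c_2/8$. Given $\omega_{E(B_R)}$, the law of $\sigma'_W$ is also $p$. Splitting according to whether $p(\sigma'_W)\leq\theta$, and using Markov's inequality, we obtain
\[
\PP(\sigma'_W\in\mathcal L)\leq Q^{c_0m}\theta+Q^{-c_2m^\gamma}+\theta^{-1}\big(Q^{-c_2m}+\varepsilon_R\big).
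\]
Let $L\to\infty$ using \eqref{eq:weak}, and then let $R\to\infty$. This gives
\[
\bP(\sigma_W\in\mathcal L)\leq3Q^{-2c_0m^\gamma}\leq Q^{-c_0m^\gamma}
\]
for large $Q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:area}]
Both upper bounds follow from \eqref{eq:upper}. Let $\mathcal L(\omega)$ be the set of all restrictions of ground states to $W$ if $\mathcal N(W)\leq Q^{c_0m}$, and the empty set otherwise. Since $\sigma$ is a ground state, Theorem \ref{thm:list} gives
\[
\PP\big(\mathcal N(W)\leq Q^{c_0m}\big)\leq Q^{-c_0m^\gamma}.
\]
For $W=B_r$ these probabilities are summable in $r$, so \eqref{eq:intro} follows from the Borel--Cantelli lemma.

Next let $\mathcal L(\omega)$ be the set of patterns on $W$ whose $\kappa_\omega$-probability is at least $Q^{-c_0m}$. There are at most $Q^{c_0m}$ of them. By Theorem \ref{thm:list}, $\sigma_W$ lies outside this list with probability at least $1/2$. Hence $\Ent(\sigma_W\mid\omega)\geq c_0mn/2$.
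\end{proof}

\subsection{Proof of Theorem \ref{thm:incongruent}}

\begin{proof}
Apply Theorem \ref{thm:list} with $W=e$ and the list consisting of one most probable pattern. This gives
\[
\bP^{(2)}(\sigma_e=\sigma'_e)=\E\sum_\eta\kappa_\omega(\sigma_e=\eta)^2\leq\E\max_\eta\kappa_\omega(\sigma_e=\eta)\leq Q^{-c_0},
\]
which proves (i).

For (ii), fix $r>2d$ and take $W=B_r$. Let $\chi(\eta,\eta')$ be the indicator that $\eta$ and $\eta'$ agree along some path from the origin to the inner boundary of $B_r$. Such a path meets at least $r$ parallel lines, so its cut is at least $r$. For $R\geq r$, Proposition \ref{prop:cluster} gives
\[
\E\sum_{\eta,\eta'}\chi(\eta,\eta')\,p_{L,R}(\eta)\,p_{L',R}(\eta')\leq2Q^{-c_2r^\gamma}+\varepsilon_R.
\]
Use \eqref{eq:weak} first in $L$ and then in $L'$. Finally let $R\to\infty$, so that $p_R(\eta)\to\kappa_\omega(\sigma_W=\eta)$ almost surely by martingale convergence. We find that, under $\bP^{(2)}$, the agreement component of the origin reaches distance $r$ with probability at most $2Q^{-c_2r^\gamma}$. It is thus almost surely finite. By translation invariance, so are all the components.

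By the ergodic theorem, the density of $\{x:\sigma_x\neq\sigma'_x\}$ exists and equals the conditional probability of $\{\sigma_0\neq\sigma'_0\}$ given the invariant $\sigma$-field. On the event that it vanishes, $\sigma$ and $\sigma'$ almost surely agree everywhere. We have just excluded this, which proves (ii).

By (ii), for almost every $\omega$, the incongruent pairs of ground states have full $\kappa_\omega\otimes\kappa_\omega$ measure. In particular the diagonal is null, so $\kappa_\omega$ is atomless. Then (T6) gives (iii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:factor}}

We first show that the disorder seen from a covariant ground state would have the same law as under $\bP$.

\begin{lemma}\label{lem:law}
Suppose that $\tau=\tau(\omega,\zeta)$ is measurable, commutes with translations, and is almost surely a ground state. Then $\omega^\tau$ has the same law as $\omega^\sigma$ under $\bP$.
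\end{lemma}

\begin{proof}
On $T_L$, write $H=H_{E(T_L)}$ and $N=L^d$. Let $\mu=e^{\beta H}/Z$ be the Gibbs measure, with marginals $\mu_x$ and $\mu_e$, and let $\rho$ be a sample from it. Gaussian integration by parts and edge-transitivity give
\[
\beta\Big(1-\E\sum_\eta\mu_e(\eta)^2\Big)=\E\,\omega_e(\rho_e)\leq a_L\leq\sqrt n.
\]
So the marginals are close to point masses for large $\beta$. In particular, $\E\Ent(\mu_x)\leq\epsilon(\beta)$, where $\epsilon(\beta)$ does not depend on $L$ and tends to zero as $\beta\to\infty$. Since $\log Z=\beta\sum_\eta\mu(\eta)H(\eta)+\Ent(\mu)$, subadditivity of entropy yields
\begin{equation}
\E\log Z\leq N\big(\beta da_L+\epsilon(\beta)\big).\label{eq:logZ}
\end{equation}

By gauge invariance, $\omega^\rho$ has density $Q^Ne^{\beta H(0)}/Z$ with respect to $\mathsf g$. This density is log-concave, because $\log Z$ is convex in the disorder. Let $h$ be a bounded $1$-Lipschitz function of $K$ tables. The sum of its $N$ translates is $\sqrt{KN}$-Lipschitz. By (T1), this sum, evaluated at $\omega^\rho$ and centered, is $KN$-subgaussian.

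Now let $\rho'$ be any random configuration on $T_L$ such that the law of $(\omega,\rho')$ is translation invariant, and let $\Delta=da_L-\E H(\rho')/N$. By \eqref{eq:logZ}, the relative entropy of the law of $(\omega,\rho')$ with respect to that of $(\omega,\rho)$ is at most
\[
-\E\log\mu(\rho')\leq N\big(\beta\Delta+\epsilon(\beta)\big).
\]
Apply \eqref{eq:DV} once to $\rho'$ and once to the torus ground state $\sigma_L$, for which $\Delta=0$. This gives
\begin{equation}
\big|\E h(\omega^{\rho'})-\E h(\omega^{\sigma_L})\big|\leq2\sqrt{2K\big(\beta\Delta+\epsilon(\beta)\big)}.\label{eq:close}
\end{equation}

Let $u(\tau)$ be the mean of $\sum_e\omega_e(\tau_e)$ over the $d$ edges that leave the origin in the positive directions. For a box $\Lambda$ of side $L$, the ground state property gives
\[
H_{E(\Lambda)}(\tau)\geq M(E(\Lambda))-2\sum_{e\in\partial\Lambda}\|\omega_e\|_\infty.
\]
The torus $T_L$ is obtained from $\Lambda$ by adding $dL^{d-1}$ edges. Hence $u(\tau)\geq\limsup_Lda_L$.

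Approximate $\tau_0$ in probability by functions of the variables $(\omega,\zeta)$ in $B_r$. Translating these functions gives covariant rules $\tau^r$ of finite range. As $r\to\infty$, we have $\E h(\omega^{\tau^r})\to\E h(\omega^\tau)$ and, by the Cauchy--Schwarz inequality, $u(\tau^r)\to u(\tau)$. For large $L$, the rule $\tau^r$ can be run on $T_L$, where it has the same values of $u$ and $\E h$. Use it as $\rho'$ in \eqref{eq:close}, so that $\Delta=da_L-u(\tau^r)$. Let $L\to\infty$ along the subsequence defining $\bP$, then $r\to\infty$, and then $\beta\to\infty$. The right side tends to zero. Such functions $h$ determine the law, so the lemma follows.
\end{proof}

We can now prove Theorem \ref{thm:factor}.

\begin{proof}
Suppose that such a map $\tau$ exists. Let $\pi$ have i.i.d.\ uniform spins, independent of $(\omega,\zeta)$. Put
\[
\hat\omega=\omega^\pi,\qquad\hat\sigma=\pi+\tau(\hat\omega,\zeta).
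\]
The pair $(\hat\omega,\zeta)$ has the law of $(\omega,\zeta)$ and is independent of $\pi$. Hence $\hat\sigma$ has i.i.d.\ uniform spins and is independent of $\omega^{\hat\sigma}=\hat\omega^{\tau(\hat\omega,\zeta)}$.

Proposition \ref{prop:basic}(i) passes to the limit. So under $\bP$, too, $\sigma$ has i.i.d.\ uniform spins and is independent of $\omega^\sigma$. The disorder can be recovered from $(\sigma,\omega^\sigma)$. Lemma \ref{lem:law} therefore shows that $(\omega,\hat\sigma)$ has law $\bP$.

The configuration $\hat\sigma$ is a covariant function of $\omega$ and the independent i.i.d.\ field $\vartheta=(\pi,\zeta)$. Fix $r$, and let $\Lambda$ be a cube made of $j^d$ disjoint translates of $B_r$. By \eqref{eq:upper}, the independence of $\vartheta$ on these translates, and stationarity,
\[
n|\partial\Lambda|\geq\Ent(\hat\sigma_\Lambda\mid\omega)\geq I(\hat\sigma_\Lambda;\vartheta_\Lambda\mid\omega)\geq j^d\,I(\hat\sigma_{B_r};\vartheta_{B_r}\mid\omega).
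\]
The left side is of order $j^{d-1}$, so the last mutual information vanishes for every $r$. Thus $\hat\sigma$ and $\vartheta$ are conditionally independent given $\omega$. Since $\hat\sigma$ is a function of $(\omega,\vartheta)$, it is almost surely a function of $\omega$ alone. Then $\kappa_\omega$ is a point mass, which contradicts Theorem \ref{thm:incongruent}(iii).
\end{proof}

\end{document}
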